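\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\C{{\bf C}}
\newcommand\R{{\bf R}}
\renewcommand\P{{\bf P}}
\newcommand\Chat{{\hat{\C}}}
\newcommand\eps{\varepsilon}
\renewcommand\phi{\varphi}
\newcommand\B{\mathcal{B}}
\newcommand\PSL{\operatorname{PSL}}
\newcommand\Rat{\operatorname{Rat}}
\newcommand\Ratbar{\overline{\Rat}}
\newcommand\Mbar{\overline{M}}
\newcommand\dist{\operatorname{dist}}
\newcommand\cm{\operatorname{cm}}
\renewcommand\mod{\operatorname{mod}}
\newcommand\head[1]{\bigskip\noindent{\bf #1}}

\begin{document}

\title[Uniform equidistribution and the moduli space]{Uniform equidistribution and the boundary of the moduli space of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

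\begin{abstract}
The moduli space of rational maps of degree $d$ has a compactification $\hat M_d$ recording the limits of all iterates, and a compactification $X_d$ recording the limit of the barycentered measure of maximal entropy. DeMarco proved that they coincide for $d=2$. We show that in every degree the limit of the $n$-th iterate alone determines the measure up to an error $C_d\theta^n$, and that the two spaces coincide only for $d=2$. The main step is an equidistribution theorem whose constant does not depend on the map. Its rate, $\theta=1-1/d$ for $d\geq3$ and $\theta=2^{-2/3}$ for $d=2$, is best possible.
\end{abstract}

\maketitle

\section{Introduction}

Fix $d\geq2$. Let $\Rat_d$ be the space of rational maps of degree $d$ on the sphere $\Chat$, and let $M_d=\Rat_d/\PSL_2\C$ be the space of conjugacy classes. A divergent sequence in $M_d$ leaves behind two kinds of data: the limits of its iterates and the limit of its measures of maximal entropy. This paper compares the two, in every degree and with explicit rates.

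\head{Two compactifications.}
The following spaces were introduced by DeMarco \cite{De2}. Let $\Mbar_d$ be the geometric invariant theory compactification of $M_d$ \cite{Si}. The space $\hat M_d$ is the closure of $M_d$ in $\prod_{n\geq1}\Mbar_{d^n}$, under the embedding $[f]\mapsto([f],[f^2],\dots)$.

Identify $\Chat$ with the unit sphere in $\R^3$, and call a probability measure {\bf barycentered} if its center of mass is the origin. Let $\B$ be the compact space of barycentered measures modulo rotations, written $\overline{BCM}/SO(3)$ in \cite{De2}. Every class in $M_d$ has a representative $f$, unique up to rotation, whose measure of maximal entropy $\mu_f$ is barycentered \cite{DE}. This defines $BC:M_d\to\B$, and $X_d$ is the closure of its graph in $\Mbar_d\times\B$.

The main theorem of \cite{De2} says that the identity of $M_2$ extends to a homeomorphism $\hat M_2\to X_2$. Examples given there show that this fails for $d\geq5$, and DeMarco suggested that a map in one direction should survive. Kiwi and Nie confirmed this \cite[Thm B]{KN}: $BC$ extends continuously to $\hat M_d$ for every $d$, and so defines a continuous surjection
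$$h:\hat M_d\to X_d .$$
Their theorem is qualitative. Okuyama has since described $\hat M_2$ over any algebraically closed field of characteristic zero \cite{Ok}.

\head{The comparison in every degree.}
For a signed measure $\eta$ on the sphere, put
$$\|\eta\|=\sup\Big\{\Big|\int\psi\,d\eta\Big|:\|\psi\|_{C^2}\leq1\Big\}.$$
This norm metrizes weak convergence of probability measures. Minimizing over rotations gives a metric $\dist$ on $\B$. Set
$$\theta=\begin{cases}1-1/d&\text{if }d\geq3,\\ 2^{-2/3}&\text{if }d=2.\end{cases}$$
Throughout, $C$ denotes a constant depending only on $d$.

\begin{theorem}\label{main}
Let $d\geq2$.
\begin{itemize}
\item[(i)] If $p,p'\in\hat M_d$ have the same $n$-th entry, for a single value of $n$, then $\dist(BC(p),BC(p'))\leq C\theta^n$.
\item[(ii)] The map $h:\hat M_d\to X_d$ is a homeomorphism if and only if $d=2$.
\end{itemize}
\end{theorem}

\noindent
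The proof of (i) is independent of \cite{KN} and shows again that $h$ exists. In (ii), the case $d=2$ is DeMarco's theorem, and the new cases are $d=3$ and $d=4$.

\head{Uniform equidistribution.}
Part (i) comes from an estimate valid on all of $\Rat_d$, with no normalization. Let $\sigma$ be spherical area, scaled to have mass one, and let $J(f)$ be the Julia set.

\begin{theorem}\label{equi}
For every $f\in\Rat_d$, every $w\in J(f)$, and every $n\geq1$,
$$\big\|d^{-n}(f^n)^*\delta_w-\mu_f\big\|\leq C\theta^n
\qquad\text{and}\qquad
\big\|d^{-n}(f^n)^*\sigma-\mu_f\big\|\leq C\theta^n .$$
Both bounds are sharp. The supremum of each left side is at least $\theta^n/C$, for all $n$ when $d\geq3$ and for all multiples $n$ of $3$ when $d=2$.
\end{theorem}

For one map at a time, equidistribution of preimages is due to Lyubich \cite{Ly} and to Freire, Lopes and Ma\~n\'e \cite{FLM}. Exponential rates were obtained in \cite{DO}, \cite{DS} and \cite{HJ}, with constants depending on $f$. Convergence at the boundary of $\Rat_d$ was studied in \cite{De1}, \cite{DF} and \cite[Thm A]{KN}. The new features of Theorem \ref{equi} are that the constant is independent of $f$ and that the best such rate is found.

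Since $f^*\mu_f=d\mu_f$, the first bound also gives uniform exponential mixing:
$$\Big|\int\psi\cdot(\chi\circ f^n)\,d\mu_f-\int\psi\,d\mu_f\int\chi\,d\mu_f\Big|\leq C\theta^n\|\psi\|_{C^2}\|\chi\|_{L^1(\mu_f)} .$$
By contrast, Fletcher and Krishtal showed that the mixing constants for $W^{1,2}$ observables tend to infinity along every divergent sequence in $M_d$ \cite{FK}.

\head{What the measure forgets.}
Part (ii) of Theorem \ref{main} follows from a more precise statement.

\begin{theorem}\label{forget}
\begin{itemize}
\item[(i)] For every $d\geq3$, some fiber of $h$ is uncountable.
\item[(ii)] For every $d\geq4$ and $N\geq1$, there are uncountably many points of $\hat M_d$ which share both their barycentered measure and their first $N$ entries.
\item[(iii)] For every $d\geq3$, some point of $\hat M_d$ is not determined by any finite number of its entries.
\end{itemize}
\end{theorem}

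\noindent
Every point of $\hat M_2$ is determined by finitely many entries \cite[Thm 1.4]{De2}, so by (iii) this property also characterizes degree two.

\head{Outline of the paper.}
Section \ref{background} collects background. In Section \ref{annuli} we bound the degree with which an iterate can cover an annulus of large modulus that separates the Julia set. This is where $\theta$ appears. The closest earlier idea is the study of ``fully ramified times'' in \cite{KN}. Section \ref{levels} combines the bound with the length--area method to prove Theorem \ref{equi}. Theorem \ref{main}(i) is proved in Section \ref{moduli}, and Theorem \ref{forget} in Section \ref{higher}. Section \ref{final} lists what remains open.

\section{Degenerate maps and barycenters}\label{background}

In this section we set up notation and state the results that we quote.

\head{Holes.}
A point $g$ of $\Ratbar_D=\P^{2D+1}$ is a pair $(P:Q)$ of forms of degree $D$. Cancelling their greatest common divisor leaves a rational map $\phi_g$, possibly constant. The zeros of the common divisor are the {\bf holes} of $g$. The multiplicity of $z$ as such a zero is its {\bf depth} $d_z(g)$. If $\phi_g\not\equiv w$, put
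$$g^*\delta_w=\phi_g^*\delta_w+\sum_z d_z(g)\,\delta_z,$$
where the first term is zero if $\phi_g$ is constant. This is the divisor of a nonzero linear combination of $P$ and $Q$, so it varies continuously with $g$. By dominated convergence, $g^*\sigma=\int g^*\delta_w\,d\sigma(w)$ is continuous on all of $\Ratbar_D$.

Write $m_z(\phi)$ for the local degree of $\phi$ at $z$, taken to be $0$ if $\phi$ is constant.

\begin{theorem}\label{limits}\cite{De1}, \cite[\S2]{De2}
Suppose that $f_k\in\Rat_D$ converges to a boundary point $g$, and let $\phi=\phi_g$. Then $f_k\to\phi$ locally uniformly away from the holes. Suppose also that $\phi$ is not a constant equal to a hole. Then $f_k^n$ converges to a point $g^n$ with $\phi_{g^n}=\phi^n$ and
$$d_z(g^n)=\sum_{j=0}^{n-1}D^{n-1-j}\,m_z(\phi^j)\,d_{\phi^j(z)}(g).$$
Moreover, $\mu_{f_k}$ converges to the purely atomic probability measure which gives each $z$ the mass $\lim_n d_z(g^n)/D^n$.
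\end{theorem}

\head{Stability.}
By \cite{Si} and \cite[\S3]{De2}, a point $g\in\Ratbar_D$ is
\begin{itemize}
\item {\bf stable} if all depths are $\leq D/2$, and those at fixed points of $\phi_g$ are $<(D-1)/2$;
\item {\bf semistable} if all depths are $\leq(D+1)/2$, and those at fixed points of $\phi_g$ are $<D/2$.
\end{itemize}
The semistable points map continuously onto $\Mbar_D$, and the stable points have a geometric quotient which is open in $\Mbar_D$. In particular, if $G$ is stable, then the fiber over $[G]$ is the conjugacy class of $G$. If in addition $[F_k]\to[G]$, then suitable conjugates of $F_k$ converge to $G$.

\head{Barycenters.}
Let $\cm(\mu)\in\R^3$ be the center of mass of $\mu$. A {\bf needle} is a measure with mass $1/2$ at each of two antipodal points. The needles form a single point $\infty\in\B$.

\begin{lemma}\label{bary}\cite{DE}, \cite[\S8]{De2}
Suppose that $\mu_{f_k}\to\mu$. If all atoms of $\mu$ have mass $<1/2$, then $BC([f_k])$ converges to the class of a barycentered M\"obius image of $\mu$. If $\mu$ has an atom of mass exactly $1/2$, then $BC([f_k])\to\infty$.
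\end{lemma}

\noindent
The first statement is the continuity of the conformal barycenter. The second is \cite[Lemma 8.4]{De2}, applied to annuli of growing modulus around the atom.

\section{Annuli that separate the Julia set}\label{annuli}

Let $f\in\Rat_d$ and $J=J(f)$, and put
$$\lambda=d\theta=\max\{d-1,\,2^{1/3}\}>1 .$$
An annulus or Jordan curve {\bf separates} $J$ if both components of its complement meet $J$. Suppose that $f$ maps a Jordan curve $\gamma$ onto a Jordan curve $\gamma'$. The image of either side of $\gamma$ is open and has its boundary in $\gamma'$, so it contains a side of $\gamma'$. Hence $\gamma$ separates $J$ whenever $\gamma'$ does.

\begin{prop}\label{window}
There is a constant $m=m(d)>0$ with the following property. Let $A_0,\dots,A_6$ be annuli of finite modulus, and suppose that $f:A_j\to A_{j+1}$ is an unbranched covering of degree $\delta_j$ for $0\leq j\leq5$. If $A_6$ separates $J$ and $\mod A_6\geq m$, then
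$$\delta_0\cdots\delta_{q-1}\leq\lambda^q\quad\text{for some }1\leq q\leq6 .$$
\end{prop}

\head{Two lemmas on annuli.}
An annulus $A$ has a conformal coordinate $\zeta$ with $0<\log|\zeta|<2\pi\mod A$. We call $\log|\zeta|$ the {\bf height}. A {\bf band} of width $w$ is the set of points with height in some closed interval of length $w$. For compatible coordinates, a covering of degree $\kappa$ multiplies heights by $\kappa$.

\begin{lemma}\label{band}
Let $w\geq1$, and suppose that $\delta_0\geq2$. If $\mod A_6$ is large enough in terms of $d$ and $w$, then $A_0$ contains a band $B_0$ of width $w$ which is disjoint from $f(B_0)$, $f^2(B_0)$ and $f^3(B_0)$.
\end{lemma}

\proof
Consider any annulus $A$. Let $\xi$ be a M\"obius map with its zero in the lower complementary component and its pole in the upper one. As a function of $\zeta$, it is univalent and omits $0$ and $\infty$. By Koebe's theorem, $|\zeta\xi'/\xi|\leq8$ at all heights at least $1$ away from the two ends. The harmonic function $\log|\xi/\zeta|$ has the same mean on every circle $|\zeta|=\text{const}$. Therefore $\log|\xi|=\log|\zeta|+\text{const}+O(1)$ at these heights.

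It follows that there is an absolute constant $C_0$ with this property. If $z_1,\dots,z_4\in A$ have increasing heights $s_1,\dots,s_4$, at least $C_0$ away from each other and from the ends, then
\begin{equation}\label{cross}
\left|\,\log\left|\frac{(z_1-z_3)(z_2-z_4)}{(z_1-z_2)(z_3-z_4)}\right|-(s_3-s_2)\right|\leq C_0 .
\end{equation}
Indeed, in the coordinate $\xi$ the cross-ratio is comparable to $\xi(z_3)/\xi(z_2)$.

Choose $L>(d^3+1)w+2C_0$. Since $\mod A_0\geq d^{-6}\mod A_6$, we may assume that $2\pi\mod A_0\geq11L$. For $1\leq i\leq10$, let $B^i\subset A_0$ be the band of heights $[iL,iL+w]$. Fix $j\in\{1,2,3\}$, and let $\kappa\in[2,d^3]$ be the degree of $f^j:A_0\to A_j$.

Suppose that $B^i$ meets $f^j(B^i)$ for four indices $i_1<\dots<i_4$, and pick a point in each intersection. Applying (\ref{cross}) to these points in both $A_0$ and $A_j$ gives
$$(\kappa-1)(i_3-i_2)L\leq(\kappa+1)w+2C_0,$$
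contrary to the choice of $L$. So each $j$ rules out at most three bands, and one of the ten remains.
\qed

\medskip
In this section, a {\bf disk} is a closed Jordan domain with analytic boundary. For disjoint disks $E$ and $E'$, let $\rho(E,E')$ be the modulus of the annulus between them. The next lemma is a form of the classical Gr\"otzsch argument.

\begin{lemma}\label{grotzsch}
Suppose that $f$ maps disjoint disks $E,E'$ properly onto disjoint disks, with degrees $\delta,\delta'$. If $\kappa=\delta+\delta'-d\geq1$, then $\rho(f(E),f(E'))\geq\kappa\,\rho(E,E')$.
\end{lemma}

\proof
Identify the annulus between $f(E)$ and $f(E')$ with a flat cylinder of circumference $1$ and length $\rho'$. All but finitely many of its vertical segments avoid the critical values. Such a segment has $d$ lifts, of which $\delta$ begin on $\partial E$ and $\delta'$ end on $\partial E'$. So at least $\kappa$ lifts cross the annulus between $E$ and $E'$.

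Let $v$ be the harmonic function on that annulus with boundary values $0$ and $1$. Its Dirichlet integral is $1/\rho(E,E')$. In the flat metric pulled back by $f$, each lift has length $\rho'$, so $\int|\nabla v|^2\geq1/\rho'$ along each crossing lift. Integrating over the segments gives $1/\rho(E,E')\geq\kappa/\rho'$.
\qed

\head{Proof of Proposition \ref{window}.}
If $\delta_0<d$, take $q=1$. So assume that $\delta_0=d$. Let $B_0$ be given by Lemma \ref{band}, and put $B_j=f^j(B_0)$. Every $B_j$ separates $J$.

\medskip\noindent{\bf Three disjoint disks.}
Let $E_0$ be the union of $B_0$ with the component of its complement not containing $B_1$. Define $E_1$ in the same way, with the indices exchanged. These disks are disjoint.

Since $f^{-1}(B_1)=B_0$, the two complementary components of $B_0$ are mapped onto the two complementary components of $B_1$. If $\Chat-E_0$ were mapped into $E_1$, it would be mapped into itself. By Montel's theorem it would then miss $J$, which is false. Hence
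$$f^{-1}(E_1)=E_0 .$$

Suppose that $E_j$ is a disk made of $B_j$ and one of its complementary components, and that it is disjoint from $E_0$. Then $f(E_j)$ misses $E_1$. By the argument principle, $f$ maps $E_j$ properly, with degree $\delta_j$, onto a disk $E_{j+1}$ of the same kind. In particular, $E_j$ contains $\delta_j-1$ critical points, counted with multiplicity. Likewise, $E_0$ contains $d-1$. Write $\rho_{ij}=\rho(E_i,E_j)$.

This defines $E_2$. The disks $E_0$ and $E_2$ have disjoint boundaries and both miss $E_1$, so they are disjoint or strictly nested. If $E_2\subset E_0$, then $f^2(E_0)\subset E_0$ and the interior of $E_0$ misses $J$, which is false. If $E_0\subset E_2$, then $\rho_{12}<\rho_{01}$, whereas Lemma \ref{grotzsch} gives
\begin{equation}\label{first}
\rho_{12}\geq\delta_1\rho_{01}.
\end{equation}
So $E_0,E_1,E_2$ are pairwise disjoint. Thus $E_3$ is defined, and it misses $E_1$.

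\medskip\noindent{\bf Case $d\geq3$.}
If $\delta_1\leq d-2$, take $q=2$, since $d(d-2)<(d-1)^2$. If $\delta_1=d-1$ and $\delta_2=1$, take $q=3$, since $d\leq(d-1)^2$. Otherwise $\delta_1\geq2$ and $\delta_1+\delta_2>d$.

In that case $E_2$ and $E_3$ are disjoint, because a common point would have more than $d$ preimages. As before, $E_0$ and $E_3$ are disjoint or nested, and $E_3\subset E_0$ is impossible. If $E_0\subset E_3$, then
$$\rho_{01}\geq\rho_{31}\geq\rho_{20}\geq\rho_{23}\geq\rho_{12}\geq2\rho_{01},$$
which is absurd. Here the first and third inequalities follow from the inclusion, the second and fourth from Lemma \ref{grotzsch}, and the last from (\ref{first}).

So $E_0,\dots,E_3$ are pairwise disjoint. As $f$ has $2d-2$ critical points, $\delta_1+\delta_2+\delta_3\leq d+2$. Hence $(\delta_1,\delta_2,\delta_3)$ is $(d,1,1)$ or $(d-1,2,1)$. In both cases $\delta_0\delta_1\delta_2\delta_3\leq2d(d-1)\leq(d-1)^4$, and we take $q=4$.

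\medskip\noindent{\bf Case $d=2$.}
If $\delta_1=\delta_2=1$, take $q=3$. Otherwise, since there are two critical points, $\delta_a=2$ for exactly one $a\in\{1,2\}$. We claim that $\delta_3=\delta_4=\delta_5=1$ once the width $w$ of $B_0$ is large enough. Then $q=6$ works, because $4=\lambda^6$.

If the claim fails, there is a sequence of examples with $w\to\infty$, with $a$ fixed, and with $\delta_j=2$ for a fixed $j\in\{3,4,5\}$. All limits below are taken along this sequence.

Let $K_0$ be the closure of $E_0-B_0$, and put $K_i=f^i(K_0)$. For $i\leq2$, the set $K_i$ is the closure of $E_i-B_i$. Each $K_i$ meets $J$. One critical point lies in $K_0$ and the other in $K_a$. The set $K_j$ contains a boundary curve of $B_j$, and since $\delta_j=2$ this curve has a critical point on each side. Therefore:
\begin{equation}\label{crit}
\text{if $K_j$ shrinks to a point, that point is a limit of critical points.}
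\end{equation}

Conjugate so that the critical point in $K_0$ is $0$, with $f(0)=\infty$ and $f(\infty)=1$. Then
$$f(z)=1+b\,\frac{1-2cz}{z^2},\qquad b\neq0 .$$
The second critical point is $1/c$, and its image is $1-bc^2$. Each of the bands $B_0,B_1,B_2$ separates the corresponding $K_i$ from two of the points $0,\infty,1$, and their moduli tend to infinity. So $K_0,K_1,K_2$ shrink to $0,\infty,1$ respectively. If $a=2$, then $c\to1$. If $a=1$, then $c\to0$ and $bc^2\to0$. After passing to a subsequence, there are four possibilities.

(1) Suppose that $b\to0$. Then a fixed neighborhood of $1$ is mapped into itself. It contains $K_2$, which meets $J$. This is a contradiction.

(2) Suppose that $b$ has a limit in $\C^*$. Then $f$ converges to some $\phi\in\Rat_2$, with critical points $0$ and $\phi^a(0)$. By (\ref{crit}), $\phi^j(0)$ is one of these. So $\phi^a(0)$ is a periodic critical point of $\phi$. A fixed neighborhood of it eventually lies in the Fatou set of $f$ and contains $K_a$, a contradiction.

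(3) Suppose that $b\to\infty$ and $a=1$. Then $cb^{1/3}\to0$. In the coordinate $z/b^{1/3}$, the maps converge in $\Rat_2$ to $z^{-2}$, and $K_0$ still shrinks to $0$. Since $0$ is a periodic critical point of $z^{-2}$, we get the same contradiction.

(4) Suppose that $b\to\infty$ and $a=2$. Locally uniformly on $\C-\{1/2\}$,
$$f(z)\to\infty,\qquad f^2(z)=1+\frac{b}{f(z)^2}-\frac{2bc}{f(z)}\to1-\frac{2z^2}{1-2z}.$$
(This is the rescaling limit of \cite{Ep}, in other coordinates.) As $K_2$ shrinks to $1$, the sets $K_3,K_4,K_5$ shrink to $\infty,3,\infty$. The critical points tend to $0$ and $1$, contradicting (\ref{crit}).
\qed

\section{Uniform equidistribution}\label{levels}

In this section we prove Theorem \ref{equi}. Fix $f\in\Rat_d$ and a M\"obius map $\xi$, and put
$$u_j=\log|\xi\circ f^j| .$$
Ignore the countably many $t\in\R$ for which the circle $\{u_0=t\}$ meets a critical orbit. For the other $t$, the set $\{u_j=t\}$ is a finite union of disjoint Jordan curves. We call them the curves of {\bf generation} $j$ and {\bf level} $t$. For such a curve $\gamma$, let $k(\gamma)$ be the degree of $f^j$ on $\gamma$.

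Let $T$ be the set of levels for which the circle $\{u_0=t\}$ separates $J$. Every curve with level in $T$ separates $J$.

\head{Length and area.}
Let $\ell$ denote length in the spherical metric, or in its pull-back by any M\"obius map. The total area is $4\pi$. Since $\int_\gamma|\nabla u_j|=2\pi k(\gamma)$, the Cauchy--Schwarz inequality gives $\ell(\gamma)^2\leq2\pi k(\gamma)\int_\gamma|\nabla u_j|^{-1}$. By the coarea formula,
\begin{equation}\label{LA}
\int_\R\ \sum_{\gamma\subset\{u_j=t\}}\frac{\ell(\gamma)^2}{k(\gamma)}\ dt\ \leq\ 8\pi^2 .
\end{equation}

\begin{prop}\label{degrees}
For all $t\in T$ outside a set of measure at most $C\lambda^n$, every curve of generation $n$ and level $t$ satisfies $k(\gamma)\leq d^6\lambda^n$.
\end{prop}

\proof
Let $m$ be as in Proposition \ref{window}. Let $V$ be the set of critical values of $f^6$, which has at most $12d$ elements and is avoided by all our curves. For distinct $a,b\in V$, choose a M\"obius map $\xi_{ab}$ with zero $a$ and pole $b$. Let $S_{ab}$ be the set of finite numbers among
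$$\log|\xi_{ab}(z)|\ \ (z\in V),\qquad\min_J\log|\xi_{ab}|,\qquad\max_J\log|\xi_{ab}| .$$
Consider only curves with level in $T$. Call such a curve {\bf bad} if, for some $a,b\in V$, it separates $a$ from $b$ and contains a point where $\log|\xi_{ab}|$ is within $\pi m$ of $S_{ab}$. Call it {\bf good} otherwise.

\medskip\noindent{\bf Step 1.} {\em A good curve $\gamma$ which separates two points of $V$ is essential in an annulus $A$ which avoids $V$, separates $J$, and has finite modulus $\geq m$.}

Let the two points be $a$ and $b$. Let $I$ be the open $\pi m$-neighborhood of the range of $\log|\xi_{ab}|$ on $\gamma$, and put $A=\{\log|\xi_{ab}|\in I\}$. Then $\mod A\geq m$. Since $I$ misses $S_{ab}$, the annulus avoids $V$. The side of $\gamma$ containing $a$ meets $J$, so $\min_J\log|\xi_{ab}|<\sup I$. This minimum is not in $I$, so it is at most $\inf I$. In the same way, the maximum is at least $\sup I$. Thus $A$ separates $J$.

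\medskip\noindent{\bf Step 2.} {\em If $\gamma$ has generation $j$ and $f(\gamma),\dots,f^j(\gamma)$ are good, then $k(\gamma)\leq d^6\lambda^j$.}

This is clear for $j\leq6$. For $j>6$, by induction it is enough to find $1\leq q\leq6$ such that $f^q$ has degree at most $\lambda^q$ on $\gamma$. If $f^6$ has degree $1$ on $\gamma$, take $q=1$. Otherwise each side of $f^6(\gamma)$ contains a point of $V$, and Step 1 gives an annulus $A_6$ containing $f^6(\gamma)$. Let $A_i$ be the component of $f^{-(6-i)}(A_6)$ containing $f^i(\gamma)$. Then $f:A_i\to A_{i+1}$ is a covering of annuli, and its degree is the degree of $f$ on $f^i(\gamma)$. Proposition \ref{window} provides $q$.

\medskip\noindent{\bf Step 3.} {\em The levels which carry a bad curve of generation at most $n$ have measure at most $C\lambda^n$.}

At such a level, take a bad curve $\gamma$ of least generation $j$. By Step 2, $k(\gamma)\leq d^6\lambda^j$. There are $a,b\in V$ and $s\in S_{ab}$ such that, in the coordinate $e^{-s}\xi_{ab}$, the curve separates $0$ from $\infty$ and meets $\{e^{-\pi m}\leq|z|\leq e^{\pi m}\}$. In the spherical metric of this coordinate, $\ell(\gamma)\geq1/C$. By (\ref{LA}), the levels arising from a given $(a,b,s,j)$ have measure at most $C\lambda^j$. The number of triples $(a,b,s)$ is bounded in terms of $d$, and $\sum_{j\leq n}\lambda^j\leq C\lambda^n$.

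\medskip
Steps 2 and 3 together prove the proposition.
\qed

\medskip
Put $\tau_n(t)=\min\{\sigma(u_n<t),\,\sigma(u_n>t)\}$.

\begin{cor}\label{tau}
$\int_T\tau_n(t)\,dt\leq C\lambda^n$.
\end{cor}

\proof
By the isoperimetric inequality, the smaller side of a Jordan curve $\gamma$ has $\sigma$-measure at most $\ell(\gamma)^2/8\pi^2$. The smaller sides of the components of $\{u_n=t\}$ are pairwise nested or disjoint. The complement of the union of their closures is therefore connected, and $u_n-t$ has constant sign there. Hence $\tau_n(t)\leq\sum_\gamma\ell(\gamma)^2/8\pi^2$. By (\ref{LA}), the levels at which all $k(\gamma)\leq d^6\lambda^n$ contribute at most $d^6\lambda^n$ to the integral. On the remaining levels, use $\tau_n\leq1/2$ and Proposition \ref{degrees}.
\qed

\head{Proof of Theorem \ref{equi}: the upper bounds.}
Write $F=f^n$ and $D=d^n$. We use two elementary facts. If $\Delta v=2\pi\eta$, then $\|\eta\|\leq C\int|v-c|\,d\sigma$ for every constant $c$. If $\chi$ is smooth and increasing and $t_0$ is a median of $u_n$, then
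\begin{equation}\label{median}
\int|\chi(u_n)-\chi(t_0)|\,d\sigma=\int_\R\tau_n(t)\,\chi'(t)\,dt .
\end{equation}

Let $w,w'$ be distinct points of $J$, and choose $\xi$ with zero $w$ and pole $w'$. Then $T=\R$ and $\Delta u_n=2\pi(F^*\delta_w-F^*\delta_{w'})$. Corollary \ref{tau} and (\ref{median}), with $\chi(t)=t$, give
$$\|F^*\delta_w-F^*\delta_{w'}\|\leq C\lambda^n .$$
Integrate in $w'$ against $\mu_f$, which is supported on $J$ and satisfies $F^*\mu_f=D\mu_f$. Dividing by $D$ gives the first bound.

For the second bound, rotate so that $0\in J$. It now suffices to show that $\|F^*\delta_0-F^*\sigma\|\leq C\lambda^n$. Take $\xi(z)=z$ and $\chi(t)=-\frac12\log(1+e^{-2t})$. The function
$$v=\chi(u_n)=-\tfrac12\log(1+|F|^{-2})$$
satisfies $\Delta v=2\pi(F^*\delta_0-F^*\sigma)$. So we need a constant $c$ with $\int|v-c|\,d\sigma\leq C\lambda^n$. Let $r=\sup_J|z|\in(0,\infty]$, so that $T=(-\infty,\log r)$.

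Suppose first that $r\geq D^{-3}$. Since $\chi'(t)=1/(1+e^{2t})$, the right side of (\ref{median}) is at most $C\lambda^n+3\log D+1\leq C\lambda^n$.

Suppose now that $r<D^{-3}$. Choose $w\in J$ with $|w|=r$, and put $Q=1/F$. The $D$ zeros $a_i$ and $D$ poles $b_i$ of $1-wQ$ lie in $J$, so they have absolute value at most $r$. On $\Omega=\{|z|\geq1/D\}$ we therefore have
$$1-wQ(z)=\text{const}\cdot\prod_{i=1}^D\frac{z-a_i}{z-b_i}=\text{const}\cdot\exp\big(O(D^2r)\big).$$
As $D^2r<1$, it follows that for $z,z'\in\Omega$,
$$|Q(z)-Q(z')|\leq CD^2\,|1-wQ(z')|\leq CD^2(1+|Q(z')|).$$
So $v=-\frac12\log(1+|Q|^2)$ stays within $2\log D+C$ of $c=v(\infty)$ on $\Omega$.

Up to its mean, $v$ is the logarithmic potential of a signed measure of total variation at most $2D$. Its distance in $L^2(\sigma)$ from its mean is thus at most $CD$. Since $\sigma(\Omega)\geq1/2$, we also have $\|v-c\|_{L^2(\sigma)}\leq CD$. The complement of $\Omega$ has measure at most $D^{-2}$, so by Cauchy--Schwarz it contributes at most $C$. Altogether $\int|v-c|\,d\sigma\leq2\log D+C\leq C\lambda^n$.
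\qed

\head{Proof of Theorem \ref{equi}: sharpness.}
Suppose that $F_k\in\Rat_D$ converges to $z^e$ locally uniformly on $\C$, where $2\leq e<D$. The limit in $\Ratbar_D$ has its only hole at $\infty$, so $\mu_{F_k}\to\delta_\infty$ by Theorem \ref{limits}. There are repelling fixed points $w_k\to1$. Since $F_k^n\to z^{e^n}$ on $\C$, the limits as $k\to\infty$ of $(F_k^n)^*\delta_{w_k}$ and $(F_k^n)^*\sigma$ give mass at least $e^n/2$ to the closed unit disk. Testing against $1/(1+|z|^2)$ shows that both errors for $F_k$ are eventually at least $(e/D)^n/C$.

For $d\geq3$, take $F_k(z)=z^{d-1}+z^d/k$. Then $e/D=\theta$.

For $d=2$, take $f(z)=(z-k)(z-1)/z^2$. Locally uniformly in $z\in\C$, we have
$$\frac1{f(z/k)}=\frac{z^2}{k^3}(1+o(1)),\qquad
f^2(z/k)=1-\frac{z^2}{k^2}(1+o(1)),\qquad
kf^3(z/k)\to z^2 .$$
So $F_k(z)=kf^3(z/k)$, the third iterate of a conjugate of $f$, has $e/D=2/8=\theta^3$. Polynomial rescaling limits of this kind are studied in \cite{Ki}.
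\qed

\section{The map $\hat M_d\to X_d$}\label{moduli}

Near a needle, a small change in a measure can move its conformal barycenter a long way. The first lemma shows that the barycentered measure itself still moves only a little. Write the sphere as $\{(x,y)\in\C\times\R:|x|^2+y^2=1\}$.

\begin{lemma}\label{recenter}
Let $\mu$ be a probability measure, and let $A$ be a M\"obius map such that $A_*\mu$ is barycentered. Then $\|A_*\mu-R_*\mu\|\leq C|\cm(\mu)|$ for some rotation $R$.
\end{lemma}

\proof
By the polar decomposition, we may assume that $A(z)=e^Lz$ with $L\geq0$, and we show that $R=\mathrm{id}$ works. Let $\mu_s$ be the image of $\mu$ under $z\mapsto e^sz$, and put $\eps=|\cm(\mu)|$. The vector field $Y$ generating this flow satisfies
$$Yy=|x|^2,\qquad Yx=-xy,\qquad Y^2x=x-2x|x|^2 .$$
Put $\alpha(s)=\int x\,d\mu_s$ and $\beta(s)=\int|x|^2d\mu_s$. Since $\beta$ is the derivative of $\int y\,d\mu_s$, we have $\int_0^L\beta\leq\eps$. Also
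$$|\alpha(0)|\leq\eps,\qquad\alpha(L)=0,\qquad|\alpha''-\alpha|\leq2\beta .$$
The Dirichlet Green function of $1-d^2/ds^2$ on $[0,L]$ lies between $0$ and $\frac12e^{-|s-s'|}$. Therefore
$$|\alpha(s)|\leq\eps e^{-s}+\int_0^Le^{-|s-s'|}\beta(s')\,ds',\qquad\text{so}\qquad\int_0^L|\alpha|\leq3\eps .$$

Let $\|\psi\|_{C^2}\leq1$. Near the pole $y=\pm1$, we have $Y\psi=\mp\,l_\pm(x)+O(|x|^2)$, where $l_\pm$ is the differential of $\psi$ at that pole. Define real linear forms $l_1,l_2$ by $l_1\pm l_2=\mp\,l_\pm$. Then $Y\psi=l_1(x)+l_2(xy)+O(|x|^2)$ on the whole sphere. Hence
$$\frac{d}{ds}\int\psi\,d\mu_s=l_1(\alpha(s))-l_2(\alpha'(s))+O(\beta(s)).$$
Each of the three terms has integral $O(\eps)$ over $[0,L]$.
\qed

\begin{lemma}\label{needle}
If a probability measure $\nu$ has an atom of mass at least $1/2-\eps$, and $|\cm(\nu)|\leq\eps$, then $\nu$ is within $C\eps$ of a needle.
\end{lemma}

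\proof
We may assume that $\eps\leq1/2$ and that the atom is at $y=1$. Remove mass $1/2-\eps$ from it, leaving a measure $\nu'$ of mass $1/2+\eps$. Then $\int(1+y)\,d\nu'\leq3\eps$ and $|\int x\,d\nu'|\leq\eps$. A function with $\|\psi\|_{C^2}\leq1$ can be written as $\psi(0,-1)+l(x)+O(1+y)$ with $l$ linear and bounded. So $\int\psi\,d\nu'=\frac12\psi(0,-1)+O(\eps)$.
\qed

\begin{prop}\label{sequences}
Fix $n$. If $[f_k]$ and $[g_k]$ are sequences in $M_d$ whose $n$-th iterates have the same limit in $\Mbar_{d^n}$, then
$$\limsup_{k\to\infty}\dist\big(BC([f_k]),BC([g_k])\big)\leq C\theta^n .$$
\end{prop}

\proof
Choose barycentered representatives, and put $D=d^n$. Pass to a subsequence which realizes the upper limit and along which
$$f_k^n\to G,\qquad g_k^n\to G',\qquad\mu_{f_k}\to\nu,\qquad\mu_{g_k}\to\nu' ,$$
with $G,G'\in\Ratbar_D$. By Theorem \ref{equi} and the continuity of the pull-back of $\sigma$, we have $\|\nu-G^*\sigma/D\|\leq C\theta^n$, and likewise for $\nu'$ and $G'$.

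Suppose that $G$ is not stable. Then it has a hole of depth at least $(D-1)/2$. So $G^*\sigma/D$ has an atom of mass at least $1/2-\theta^n$, and its center of mass is $O(\theta^n)$. By Lemma \ref{needle}, $\nu$ is within $C\theta^n$ of a needle. This proves the proposition when neither $G$ nor $G'$ is stable.

Otherwise we may assume that $G$ is stable. Then $[g_k^n]\to[G]$, so there are conjugates $\tilde g_k$ of $g_k$ with $\tilde g_k^n\to G$. Theorem \ref{equi} applies to $\tilde g_k$ as well, and gives $\|\mu_{\tilde g_k}-\nu\|\leq C\theta^n$ for large $k$. In particular, $|\cm(\mu_{\tilde g_k})|\leq C\theta^n$. By Lemma \ref{recenter}, the barycentered measure $\mu_{g_k}$ is within $C\theta^n$ of a rotation of $\mu_{\tilde g_k}$, and therefore within $C\theta^n$ of a rotation of $\nu$.
\qed

\head{Proof of Theorem \ref{main}(i).}
Two sequences in $M_d$ converging to the same point of $\hat M_d$ satisfy the hypothesis of Proposition \ref{sequences} for every $n$. Since $\B$ is compact, $BC$ has a limit at every point of $\hat M_d$, and so it extends continuously. Now apply the proposition to sequences converging to $p$ and $p'$.
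\qed

\section{Higher degrees}\label{higher}

In this section we prove Theorem \ref{forget}. The families are in the spirit of those in \cite[\S10]{De2}. Each one gives a point of $\hat M_d$ after passing to a subsequence. Implied constants here may depend on the family.

\head{Cubic maps.}
For $a\in\C$, let
$$f_t(z)=t\,\frac{1+az+z^3}{z},\qquad t\to0 .$$
In homogeneous coordinates, $f_t=(tS:zw^2)$ with $S=w^3+azw^2+z^3$. So $f_t\to(0:zw^2)$. This limit has constant value $0$, a hole of depth $1$ at $0$, and a hole of depth $2$ at $\infty$. It is semistable and independent of $a$.

Direct substitution gives
$$f_t^2\to G_a=z^2w^4\cdot(zw^2:S)\in\Ratbar_9 .$$
Here $\phi_{G_a}(z)=z/(1+az+z^3)$. The hole at $0$ has depth $2$ and is fixed, with local degree $1$. The hole at $\infty$ has depth $4$ and is mapped to $0$, with local degree $2$. So $G_a$ is stable. A conjugacy between $G_a$ and $G_b$ must fix $0$ and $\infty$, and this forces $a^3=b^3$.

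By Theorem \ref{limits}, the limit of $\mu_{f_t}$ gives $\infty$ the mass
$$\frac49+\sum_{j\geq1}\frac{2\cdot2}{9^{j+1}}=\frac12 .$$
By Lemma \ref{bary}, $BC([f_t])\to\infty$. Thus all these families have the same limit in $X_3$, while their second iterates have uncountably many limits in $\Mbar_9$. This proves Theorem \ref{forget}(i) for $d=3$.

\head{Counting depths.}
The remaining examples use the following observation. Remove from the sphere small disjoint open disks about the poles of $f\in\Rat_d$, and let $X$ be what is left. Suppose that $f(X)$ lies in a closed round disk $U\subset\C$.

\begin{lemma}\label{count}
If $z_0\notin f^{n-1}(U)$, then $(f^n)^*\delta_{z_0}$ gives mass $e\,d^{n-1}$ to the disk about each pole of order $e$, and no mass to $X$.
\end{lemma}

\proof
The complement of $U$ is connected and misses $f(X)$. So each of its points has as many preimages in a given disk as $\infty$ does. All $d^{n-1}$ preimages of $z_0$ under $f^{n-1}$ lie in this complement.
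\qed

\head{Proof of Theorem \ref{forget}(ii).}
Let $d\geq4$ and $q>N$. Fix a monic polynomial $P$ of degree $d-2$ with simple roots. Choose $\kappa$ so that $0$ has exact period $q$ under $W\mapsto W^2+\kappa$. Let $c\in\C$ with $P(c)\neq0$. By the open mapping theorem, there are $\kappa_t\to\kappa$, as $t\to0$, such that the $q$-th iterate of $W^2+\kappa_t$ sends $0$ to $ct$. Put
$$f_t(z)=\frac{\kappa_t}{t}+t\Big(z^2+\frac1{P(z)}\Big).$$
In the coordinate $W=tz$, this map is $W^2+\kappa_t+t^2/P(W/t)$. The last term is $O(t^d)$ away from $W=0$.

Fix $X$ as above, in the coordinate $z$. Then $f_t(X)$ lies in a disk $U_t$ of the form $|W-\kappa_t|\leq O(t^2)$. For $1\leq n\leq q$, the set $f_t^{n-1}(U_t)$ lies within $O(t^2)$, in the coordinate $W$, of the $n$-th iterate of $0$ under $W^2+\kappa_t$. In the coordinate $z$, it therefore tends to $\infty$ for $n<q$ and to $c$ for $n=q$.

By Lemma \ref{count}, $f_t^n$ converges for $n\leq q$ to a point $G_n$ with holes of depth $d^{n-1}$ at the roots of $P$ and of depth $2d^{n-1}$ at $\infty$. The map $\phi_{G_n}$ is the constant $\infty$ for $n<q$, and the constant $c$ for $n=q$.

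The point $G_q$ is stable and has at least three holes. So only finitely many values of $c$ give the same class $[G_q]$. By Theorem \ref{limits}, applied to $f_t^q$,
$$\mu_{f_t}\to\frac2d\,\delta_\infty+\frac1d\sum_{P(z)=0}\delta_z .$$
By Lemma \ref{bary}, the limit of $BC([f_t])$ does not depend on $c$.

It remains to see that the limit of $[f_t^n]$ does not depend on $c$ for $n<q$. If $d\geq5$, then $G_n$ is semistable, and this is clear. If $d=4$, use the coordinate $W$. There $f_t\to g$, where $\phi_g=W^2+\kappa$ and the only hole is $0$, of depth $2$. For $n<q$, Theorem \ref{limits} shows that $g^n$ has depth $4^n/2$ at $0$, which is not fixed by $\phi_g^n$. The other holes have total depth $4^n/2-2^n$. So $g^n$ is stable, and $[f_t^n]\to[g^n]$.
\qed

\medskip
Taking $N=1$ gives Theorem \ref{forget}(i) for $d\geq4$. Together with the cubic example and \cite[Thm 1.1]{De2}, this completes the proof of Theorem \ref{main}(ii).

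\head{Proof of Theorem \ref{forget}(iii).}
Let $d\geq3$, and now let $P$ have degree $d-1$ and simple roots. Let $|\omega|=1$, and let $q\in\{2,3,\dots,\infty\}$ be the order of $\omega\neq1$. Put
$$f_s(z)=\omega z+s+\frac1{P(z)},\qquad s\to\infty .$$
The set $f_s(X)$ lies in a disk $U_s$ of bounded radius about $s$. For finite $n\leq q$ and $z\in U_s$,
$$f_s^{n-1}(z)=s(1+\omega+\dots+\omega^{n-1})+\omega^{n-1}(z-s)+o(1).$$
By Lemma \ref{count}, for $n<q$ the iterate $f_s^n$ converges to the point $G_n$ with constant value $\infty$ and holes of depth $d^{n-1}$ at $\infty$ and at each root of $P$. This point is semistable and does not depend on $\omega$. Taking $q=\infty$ shows that $p=([G_1],[G_2],\dots)$ belongs to $\hat M_d$.

Now let $q$ be finite. Any limit $G$ of $f_s^q$ has $\phi_G(z)=z+\omega^{-1}/P(z)$. By Lemma \ref{count} with $z_0=\infty$, its depths are at most $d^{q-1}<(d^q-1)/2$. So $G$ is stable. It is not conjugate to $G_q$, because $\phi_G$ is not constant. Thus for every $q$ there is a point of $\hat M_d$, different from $p$, with the same first $q-1$ entries.
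\qed

\section{Final remarks}\label{final}

The rate in Theorem \ref{equi} is optimal, but the maps which show this are not barycentered. We do not claim that $\theta$ is the best base in Theorem \ref{main}(i), and we have not determined that base.

In degree $2$, the measure and the first iterate determine a point of $\hat M_2$. In degrees $d\geq4$, Theorem \ref{forget}(ii) shows that the measure and a fixed number of iterates never suffice. In degree $3$ we have shown only that one iterate is not enough. Whether the measure and the first two iterates give a model for $\hat M_3$ is left open, as is the problem, raised in \cite{De2}, of finding a concrete model for $\hat M_d$ in general.

\end{document}
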